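# Which manifolds repel rational points?

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an analytic nondegenerate manifold in $\mathbb R^n$, let $\eta_*$ be the least value of $(d'+2)/(2m'+d')$, where $d'$ and $m'$ are the dimension and codimension of a linear projection of the manifold. We prove the predicted lower bound for the number of rational points of height about $Q$ within $\epsilon/Q$ of the manifold when $\epsilon\ge CQ^{-\eta_*}$. Our main result classifies, in every dimension and codimension, the manifolds for which $C$ cannot be taken arbitrarily small. They are those that project rationally onto an open part of an anisotropic form of a quadric, a Veronese variety, a Segre variety, a Grassmannian or the Cayley plane with the same exponent. For these varieties, whose codimension is unbounded, we find the exact distance to rational points and the Hausdorff dimension of the well approximable points.

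## 1. Introduction

This paper identifies the submanifolds of $\mathbb R^n$ that keep rational points as far away as their geometry permits. Throughout, $\mathcal M\subset\mathbb R^n$ is a bounded connected analytic manifold of dimension $d\ge1$ and codimension $m\ge1$. It is assumed to be *nondegenerate*, that is, not contained in an affine hyperplane. Following [BD], we study
$$
N(\epsilon,t)=\#\Big\{(q,\mathbf p)\in\mathbb Z^{n+1}_{\rm prim}:\ \operatorname{dist}(\mathbf p/q,\mathcal M)\le \epsilon e^{-t},\ \ e^{t-1}\le q<e^t\Big\}.
$$
A comparison with volume suggests that
$$
N(\epsilon,t)\gg\epsilon^m e^{t(d+1)}. \tag{1.1}
$$
Let $\eta(\mathcal M)$ be the supremum of those $\eta$ for which (1.1) holds whenever $t$ is large and $e^{-\eta t}\le\epsilon<1$.

For hypersurfaces, Beresnevich [B] proved (1.1) for $\epsilon\ge Ce^{-t}$. This is sharp, because a rational quadric without rational points has $N(\epsilon,t)=0$ for $\epsilon\le ce^{-t}$. Smith [Sm] showed that rational quadrics are the only obstruction: for all other nondegenerate hypersurfaces, $C$ may be taken arbitrarily small. For irrational quadrics, this phenomenon goes back to Margulis's proof of the Oppenheim conjecture.

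In higher codimension, $\eta(\mathcal M)\ge1/m$ by [B], and $\eta(\mathcal M)\ge3/(2n-1)$ by Schindler, Srivastava and Technau [SST]. Beresnevich and Datta [BD] recently improved both bounds to
$$
\eta(\mathcal M)\ge\frac{3}{2m+1},\qquad\text{and to}\qquad \eta(\mathcal M)\ge\frac{k+3}{2m+k+1}\ \text{ for $k$-high nondegenerate }\mathcal M. \tag{1.2}
$$
The largest of these exponents is $(d+2)/(2m+d)$. It also occurs in Srivastava's work [Sr] under a strong curvature condition. These results leave open whether this exponent can be sharp when $m\ge2$, and what takes the place of the quadrics. We answer both questions.

We first attach an exponent to each manifold. Put $V=\mathbb R^{n+1}$ and $\widehat{\mathcal M}=\{q(1,y):q>0,\ y\in\mathcal M\}$. For a proper linear subspace $W\subset V$, let $d_W+1$ be the generic rank of the map $\widehat{\mathcal M}\to V/W$, and put $m_W=\operatorname{codim}W-d_W-1$. These are the dimension and codimension of the projection of $\mathcal M$ to $\mathbb P(V/W)$. Nondegeneracy gives $d_W\ge1$ when $\operatorname{codim}W\ge2$. Define
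$$
\eta_*=\eta_*(\mathcal M)=\min_{\operatorname{codim}W\ge2}\ \frac{d_W+2}{2m_W+d_W}.
$$
Call $\mathcal M$ *semistable* if $\eta_*=(d+2)/(2m+d)$. All curves and hypersurfaces are semistable.

Next we describe the obstructions. A *Jordan form* is a form $P$ of degree $r\ge2$ with rational coefficients which, after an invertible complex linear substitution, appears in the table below. These are the norms of simple Jordan algebras. Let $X_P$ be the cone on which all derivatives of $P$ of order at most $r-2$ vanish. It defines a smooth projective variety, whose dimension and codimension are as shown.

| $P$ | $\mathbb P(X_P)$ | $d$ | $m$ |
|---|---|---|---|
| nonsingular quadratic form in at least 3 variables | quadric | any | $1$ |
| determinant of symmetric $r\times r$ matrices | Veronese variety | $r-1$ | $r(r-1)/2$ |
| determinant of $r\times r$ matrices | Segre variety | $2(r-1)$ | $(r-1)^2$ |
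| Pfaffian of alternating $2r\times2r$ matrices | Grassmannian of planes | $4(r-1)$ | $(r-1)(2r-3)$ |
| the $E_6$-invariant cubic in 27 variables | Cayley plane | $16$ | $10$ |

In every row, $(d+2)/(2m+d)=1/(r-1)$. We call $P$ *anisotropic* if it has no nontrivial rational zero.

**Definition.** $\mathcal M$ is *exceptional* if there are a surjective rational linear map $\pi:V\to\mathbb R^l$ and an anisotropic Jordan form $P$ of degree $r$ on $\mathbb R^l$ such that $\pi(\widehat{\mathcal M})\subset X_P$ and $\eta_*=1/(r-1)$.

By the definition of $\eta_*$, the image then has full dimension in $X_P$. Both $\eta_*$ and exceptionality are unchanged on passing to a connected open piece of $\mathcal M$. Here is the main result.

**Theorem 1.1.** *Let $\mathcal M$ be an analytic nondegenerate manifold.*

1. *There is $C>0$ such that (1.1) holds for all large $t$ and $Ce^{-\eta_*t}\le\epsilon<1$.*
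2. *If $\mathcal M$ is not exceptional, this is true for every $C>0$, with constants depending on $C$.*
3. *If $\mathcal M$ is exceptional, there is $c>0$ such that for $\epsilon\le ce^{-\eta_*t}$ every point counted by $N(\epsilon,t)$ lies in $\ker\pi$. Hence, in this range and for large $t$, $N(\epsilon,t)=0$ on every piece of $\mathcal M$ whose closure misses $\mathbb P(\ker\pi)$.*

Part 1 contains both bounds in (1.2). Indeed, $d_W\ge1$ and $m_W\le m$, while $k$-high nondegeneracy implies $d_W\ge\min(k+1,\operatorname{codim}W-1)$. Part 2 is the substance of the theorem. It applies, for example, to every curve with $n\ge3$, and to every manifold lying in no algebraic hypersurface defined over $\mathbb Q$.

**Corollary 1.2.** *Let $P$ be an anisotropic Jordan form of degree $r$ on $V$, and let $\mathcal M$ be a bounded connected open piece of $\{y\in\mathbb R^n:(1,y)\in X_P\}$. Then $\mathcal M$ is nondegenerate and semistable. There are $c,C>0$ such that, for large $t$,*
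$$
N(\epsilon,t)\asymp\epsilon^me^{t(d+1)}\ \text{ if }\ Ce^{-t/(r-1)}\le\epsilon<1,\qquad N(\epsilon,t)=0\ \text{ if }\ \epsilon\le ce^{-t/(r-1)}.
$$

Such manifolds exist for every $r$. Take a central division algebra of degree $r$ over $\mathbb Q$ which splits over $\mathbb R$, and let $P$ be its reduced norm. Then $\mathcal M$ consists of rank one matrices, and $\eta(\mathcal M)=1/\sqrt m$ exactly. For $r\ge3$, the bounds (1.2) give at most $2/(m+1)$ here, because the vanishing of a $2\times2$ minor rules out $k$-high nondegeneracy for $k\ge2$.

### 1.1. Lattices at the critical scale

Locally $\mathcal M=F(U)$, where $U\subset\mathbb R^d$ is open and connected and $F(x)=(x,f(x))$. Write vectors of $V$ as $(q,\mathbf a,\mathbf b)\in\mathbb R\times\mathbb R^d\times\mathbb R^m$, and let $e_0=(1,0,0)$. Put $\theta=2/(1+\eta_*)\in[1,2)$ and
$$
u(x)(q,\mathbf a,\mathbf b)=\big(q,\ \mathbf a-qx,\ \mathbf b-qf(x)-Df(x)(\mathbf a-qx)\big),
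$$
$$
a_s=e^{-\theta s}\operatorname{diag}(1,e^sI_d,e^{2s}I_m),\qquad \Lambda_s(x)=a_su(x)\mathbb Z^{n+1}.
$$
Up to normalisation, these are the lattices of [BY] and [BD]. A vector of $\Lambda_s(x)$ near $Re_0$ gives a rational point near $\mathcal M$, with $\epsilon\asymp R^{2/\theta}e^{-\eta_*t}$. Quantitative nondivergence supplies such vectors when $R$ is large. The following theorem supplies them for all $R$.

**Theorem 1.3.** *Let $F(U)$ be semistable and not exceptional. For every ball $B\subset U$, every $R>0$ and every neighbourhood $\Omega$ of $Re_0$,*
$$
\liminf_{s\to\infty}\ \mu_d\{x\in B:\ \Lambda_s(x)\text{ has a primitive vector in }\Omega\}>0,
$$
*where $\mu_d$ is Lebesgue measure.*

*Remark 1.1.* As in [Sm], the dynamical input is Ratner's theorem. We obtain unipotent invariance by Shah's twisting argument [Sh2], and we use the linearisation method of Dani and Margulis [DM]. The use of submodularity follows [ABRS], and Lemma 2.3 is a version of P. Yang's linear stability theorem [Y]. The new step is to extract from a limit measure a rational quotient of $V$ on which the limiting group can be classified.

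*Remark 1.2.* Part 2 is ineffective, and no general rate is possible even for quadrics [Sm]. We do not determine $\eta(\mathcal M)$ for nonexceptional manifolds. Nor do we recover Smith's results for $C^4$ hypersurfaces, or his power saving for planar curves.

## 2. Preliminaries

### 2.1. Notation and weights

Write $V=V_0\oplus V_1\oplus V_2$ for the above splitting, and $a_s=\exp(sZ_0)$. Thus $Z_0=j-\theta$ on $V_j$. Put $\tilde F=(1,F)$ and $\ell(x)=\mathbb R\tilde F(x)$. Let $T(x)$ be the span of $\tilde F(x)$ and its first derivatives. Then $u(x)\ell(x)=V_0$ and $u(x)T(x)=V_0\oplus V_1$. We often use the fact that a nonzero analytic function on $U$ vanishes only on a null set.

A *tensor space* is a space $V^{\otimes i}\otimes(V^*)^{\otimes j}$. The eigenvalues of $Z_0$ on it are called *weights*. For a tensor $v\neq0$, let $\omega_x(v)$ be the largest weight occurring in $u(x)v$. This is the exponential growth rate of $\|a_su(x)v\|$, and it takes its maximal value for almost every $x$.

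For a subspace $I$ of a tensor space, put $\operatorname{gr}_xI=\lim_{s\to\infty}a_su(x)I$. Let $\omega_x(I)$ be the trace of $Z_0$ on $\operatorname{gr}_xI$. It equals $\omega_x$ of a multivector representing $I$.

If $W\subset V$, then $\operatorname{gr}_xW$ is the sum over $j$ of the projections of $u(x)W\cap(V_0+\dots+V_j)$ to $V_j$. For proper $W$ and almost every $x$, these have codimensions $1,d_W,m_W$. Define
$$
\delta(W)=\theta\operatorname{codim}W-d_W-2m_W,\qquad \delta(V)=0 .
$$
The definition of $\eta_*$ gives $\delta\ge0$. Also
$$
\omega_x(W)=\delta(W)-\delta(0)\ \text{ for almost every }x,\qquad \det a_s=e^{-\delta(0)s}. \tag{2.1}
$$

Call $W$ *critical* if $\delta(W)=0$. The proper critical subspaces are those attaining the minimum $\eta_*$. They have $d_W,m_W\ge1$, since $\theta\ge1$. Semistability means that $0$ is critical.

### 2.2. Auxiliary lemmas

**Lemma 2.1.** *An intersection of critical subspaces is critical.*

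*Proof.* For almost every $x$,
$$
\delta(W)=d+2-\dim(W\cap\ell(x))-\dim(W\cap T(x))-(2-\theta)\operatorname{codim}W .
$$
Hence $\delta(W\cap W')+\delta(W+W')\le\delta(W)+\delta(W')$. Now use $\delta\ge0$. ∎

We write $\lambda_i(\Lambda)$ for successive minima. The next lemma is in essence the primitivity argument of [BD, §4].

**Lemma 2.2.** *Let $\Omega\subset\mathbb R^l$ be nonempty, bounded and open, and let $\Lambda$ be a lattice with $\lambda_l(\Lambda)$ small enough in terms of $\Omega$. Then every coset of $\Lambda$ has $\gg_\Omega1/\det\Lambda$ points in $\Omega$. If $l\ge2$, then $\Lambda$ has $\gg_\Omega1/\det\Lambda$ primitive vectors in $\Omega$.*

*Proof.* In a reduced basis, $\|\sum c_ib_i\|\asymp\max|c_i|\lambda_i$. So $\Omega$ contains a coordinate box with sides $L_i\asymp1/\lambda_i$, on which $|c_i|\ll L_i$. Since $\prod L_i\asymp1/\det\Lambda$, the first claim follows.

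The number of integer pairs $(c_1,c_2)$ in the box which are not coprime is at most
$$
O(L_1)+\sum_{p\ll L_2}\Big(\frac{L_1}p+1\Big)\Big(\frac{L_2}p+1\Big)\le\tfrac12L_1L_2+O(L_1\log L_2),
$$
where $p$ runs over primes. This gives the second claim. ∎

**Lemma 2.3.** *If $F(U)$ is semistable, then every real tensor $v\ne0$ has $\omega_x(v)\ge0$ for almost every $x$.*

*Proof.* Points $x_1,\dots,x_L$ define $L$ filtrations on each tensor space, compatibly with tensor products. Define the slope of a subspace $I\neq0$ as $\sum_j\omega_{x_j}(I)/(L\dim I)$. By the tensor product theorem for multifiltered spaces ([FW, §4]; see also [A]), the least slope of a subspace is additive under tensor products.

Let $A$ be the dimension of the space of functions spanned by the minors of $u(x)$. For almost every choice of the $x_j$, no nonzero function in this space vanishes at $A$ of them. By (2.1), every $W\subset V$ then has $\omega_{x_j}(W)\ge0$ for all but at most $A$ indices $j$. Also $\omega_x(W^\perp)=\omega_x(W)$, because $\det a_s=1$.

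So the least slopes in $V$ and $V^*$ are at least $-O(1/L)$, and the same follows for the given tensor space. Apply this to $\mathbb Rv$ and let $L\to\infty$. We get $\max_x\omega_x(v)\ge0$. ∎

The representations in the next lemma form a classical list.

**Lemma 2.4.** *Let $Y$ be a complex vector space, and let $\mathfrak s\subset\mathfrak{sl}(Y)$ be semisimple and act irreducibly. Suppose $Y=Y_0\oplus Y_1\oplus Y_2$ with nonzero summands and $\dim Y_0=1$, and that some $Z\in\mathfrak s$ acts on $Y_j$ by $j-\theta$. Let $\mathfrak s_j$ be the $j$-eigenspace of $\operatorname{ad}Z$. Then:*

1. *$\mathfrak s_1Y_0=Y_1$.*
2. *An element $E\in\mathfrak s_1$ with $E^2\neq0$ lies in no proper ideal of $\mathfrak s$.*
3. *The ring of invariant polynomials is either $\mathbb C$, or $\mathbb C[P]$ with $P$ in the table. In the second case $Y_0\subset X_P$, and $\dim Y_1,\dim Y_2$ are the numbers $d,m$ in the table.*

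*Proof.* The line $Y_0$ is stable under $\bigoplus_{j\le0}\mathfrak s_j$, so it generates $Y$ under $\bigoplus_{j>0}\mathfrak s_j$. This gives 1.

Choose a Cartan subalgebra containing $Z$, and simple roots for which the integers $n_\alpha=-\alpha(Z)$ are nonnegative. Then $Y_0$ is the highest weight line. Write its weight as $\lambda=\sum\lambda_\alpha\varpi_\alpha$ in terms of the fundamental weights. If $\lambda_\alpha>0$, then $\lambda-\alpha$ is a weight, and so $n_\alpha\ge1$.

The lowest weight is $-\lambda^*$, where $*$ denotes duality. Let $c_\alpha$ be the coefficient of $\alpha$ in $\varpi_\alpha+\varpi_\alpha^*$. A fundamental weight has positive coefficients at all simple roots of its simple factor. Therefore
$$
2=(\lambda+\lambda^*)(-Z)\ge\sum_\alpha\lambda_\alpha c_\alpha. \tag{2.2}
$$
The numbers $c_i$ are as follows.

- For $A_l$, $c_i=\min(i,l+1-i)$.
- For $B_l$ and $C_l$, $c_i=2i$ if $i<l$, and $c_l=l$.
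- For $D_l$, $c_i=2i$ if $i\le l-2$, and $c_{l-1}=c_l=\lfloor l/2\rfloor$.
- For the exceptional types, $c_i\ge3$, except that $c_1=c_6=2$ for $E_6$.

The adjoint representation of $A_l$ with $l\ge2$ has $\lambda+\lambda^*=2\sum\alpha$, which violates the equality in (2.2). Hence $(\mathfrak s,Y)$ is one of
$$
\mathfrak{sl}(Y),\quad\mathfrak{sp}(Y),\quad\mathfrak{so}(Y),\quad \operatorname{Sym}^2\mathbb C^a,\quad\textstyle\bigwedge^2\mathbb C^a,\quad\mathbb C^a\otimes\mathbb C^b,\quad(\mathfrak{so}_{10},\mathbb C^{16}),\quad(\mathfrak e_6,\mathbb C^{27}).
$$

The only nonsimple case is $\mathfrak{sl}_a\oplus\mathfrak{sl}_b$. There each component of $Z$ has just two eigenvalues, so an element of $\mathfrak s_1$ lying in one factor has square zero. This gives 2.

The invariants of these representations are known [SK]. There is a dense orbit for $\mathfrak{sl}(Y)$, $\mathfrak{sp}(Y)$, $\mathbb C^{16}$, $\bigwedge^2\mathbb C^a$ with $a$ odd, and $\mathbb C^a\otimes\mathbb C^b$ with $a\ne b$. In the other cases the invariants are generated by a form $P$ in the table, and $X_P\setminus\{0\}$ is the orbit of highest weight vectors.

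In these last cases (2.2) is an equality throughout. So $n_\alpha=1$ on the support of $\lambda$, and $n_\alpha=0$ elsewhere. Each simple factor has one root in this support, and it occurs once in the highest root. Hence $\mathfrak s_2=0$, and the tangent space $\mathfrak sY_0$ to $X_P$ is $Y_0\oplus Y_1$. This gives 3. ∎

### 2.3. Results of Kleinbock–Margulis and Ratner

A function $\varphi$ is *$(C,\alpha)$-good* on a set if, for every ball $B$ in that set and every $\kappa>0$,
$$
\mu_d\{x\in B:|\varphi(x)|<\kappa\sup\nolimits_B|\varphi|\}\le C\kappa^\alpha\mu_d(B).
$$
Near any point, all members of a finite dimensional space of analytic functions are good with the same constants [K, Corollary 3.3]. So are maxima of their absolute values.

**Theorem KM** [KM, Theorem 5.2]. *Let $h:3^lB\to GL_l(\mathbb R)$ be continuous. Suppose that, for each nonzero decomposable integer multivector $y$, the function $\|h(x)y\|$ is $(C,\alpha)$-good on $3^lB$ and has supremum at least $1$ on $B$. Then for all $\lambda>0$,*
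$$
\mu_d\{x\in B:\lambda_1(h(x)\mathbb Z^l)<\lambda\}\ll_{l,d,C,\alpha}\lambda^\alpha\mu_d(B).
$$

We shall also use a compactness observation. Let $b_s$ be a diagonal one-parameter group and $\phi$ a continuous matrix function. Suppose that, for every nonzero $y$ in a closed cone, $\|b_s\phi(x)y\|$ has nonnegative growth rate for some $x\in B$. Projecting to the noncontracted eigenspaces and using compactness of the unit sphere, we get
$$
\sup_{x\in B}\|b_s\phi(x)y\|\gg\|y\|\qquad\text{for all }s\ge0\text{ and all }y\text{ in the cone}. \tag{2.3}
$$

**Lemma 2.5.** *Let $\phi:U\to GL_l(\mathbb R)$ be analytic, and let $B$ be a sufficiently small ball about a given point. Suppose that, for every nonzero real decomposable $y$, the growth rate of $\|b_s\phi(x)y\|$ is nonnegative for almost every $x$. Then*
$$
\mu_d\{x\in B:\lambda_1(b_s\phi(x)\mathbb Z^l)<\lambda\}\ll\lambda^\alpha
$$
*for some $\alpha>0$, uniformly in $s\ge0$. If the rate is positive for all rational $y$, then $\lambda_1(b_s\phi(x)\mathbb Z^l)\to\infty$ in measure on $B$.*

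*Proof.* Let $\varrho_s$ be the infimum of $\sup_B\|b_s\phi(x)y\|^{1/j}$ over $1\le j\le l$ and nonzero decomposable $y\in\bigwedge^j\mathbb Z^l$. Theorem KM, applied to $\varrho_s^{-1}b_s\phi$, bounds the measure by $O((\lambda/\varrho_s)^\alpha)$. By (2.3), $\varrho_s\gg1$. Under the last hypothesis $\varrho_s\to\infty$, because by (2.3) only finitely many $y$ can ever give a value below a fixed bound. ∎

Let $\Gamma=SL_{n+1}(\mathbb Z)$. We identify $X=SL_{n+1}(\mathbb R)/\Gamma$ with the space of unimodular lattices.

**Theorem R** ([R], with [Sh1, Proposition 3.2]). *Let $E$ be a nilpotent matrix and $g\in SL_{n+1}(\mathbb R)$. Let $\mathbf H_g$ be the smallest algebraic $\mathbb Q$-subgroup containing $g^{-1}\exp(\mathbb RE)g$, and put $H_g=\mathbf H_g(\mathbb R)^\circ$. Then $\exp(\mathbb RE)g\Gamma$ has closure $gH_g\Gamma$, and it equidistributes with respect to the $gH_gg^{-1}$-invariant probability measure on this closure.*

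The group $\mathbf H_g$ is connected and has no nontrivial characters. Indeed, the common kernel of its characters is a $\mathbb Q$-subgroup containing all its unipotent elements.

## 3. Proof of Theorem 1.3

In this section $F(U)$ is semistable, so that $\det a_s=1$.

### 3.1. Unipotent invariance

Almost every $z\in\mathbb R^d$ has the following property:
$$
\text{for every rational }W\text{ with }m_W\ge1,\qquad \partial_z^2\tilde F(x)\notin T(x)+W\ \text{ for almost every }x. \tag{3.1}
$$
To see this, fix $W$ and work on the open set where $T(x)+W$ has maximal dimension. If this proper subspace always contained the second derivatives of $\tilde F$, it would be locally constant, contrary to nondegeneracy. By analyticity, the condition therefore holds for almost every $(x,z)$. There are only countably many $W$.

Fix such a $z$. The matrix $\Phi_x=(\partial_zu)(x)u(x)^{-1}$ acts by
$$
\Phi_x(w_0,w_1,w_2)=\big(0,\,-w_0z,\,-D^2f(x)(z,w_1)\big).
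$$
Thus $[Z_0,\Phi_x]=\Phi_x$ and $\Phi_x^2e_0=u(x)\partial_z^2\tilde F(x)$. The conclusion of (3.1) says that $\Phi_x^2e_0\notin\operatorname{gr}_xW$.

For almost every $x_1$, we have $\partial_z^2f(x_1)\ne0$, and the map $D^2f(x_1)(z,\cdot):V_1\to V_2$ has the largest rank attained on $U$. Near such a point, choose an analytic basis of $V_1$ which begins with $z$ and ends with a basis of the kernel of $D^2f(x)(z,\cdot)$. Choose an analytic basis of $V_2$ which begins with the nonzero images of these vectors. Together with $e_0$, they form a basis in which $\Phi_x$ has a constant matrix.

Hence there is an analytic $\rho(x)\in SL(V)$, commuting with $a_s$, such that
$$
\rho(x_1)=1,\qquad\rho(x)\Phi_x\rho(x)^{-1}=E:=\Phi_{x_1}.
$$
Put $g_s(x)=a_s\rho(x)u(x)$, and replace $B$ by a small closed ball about $x_1$. We may assume that the linear combinations of the matrix coefficients of $\rho u$ in $\bigwedge\mathfrak{sl}(V)$ are uniformly good on $3B$.

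Let $\nu_s$ be the image of normalised Lebesgue measure on $B$ under $x\mapsto g_s(x)\Gamma$. By (2.1), Lemma 2.5 and Mahler's criterion, these measures are tight. Fix any limit $\nu=\lim\nu_{s_i}$ with $s_i\to\infty$.

**Lemma 3.1.** *The probability measure $\nu$ is invariant under $\exp(\mathbb RE)$.*

*Proof.* The matrix $h(\tau)=a_su(x+\tau e^{-s}z)u(x)^{-1}a_{-s}$ satisfies $h(0)=1$ and $h'=\Phi_{x+\tau e^{-s}z}\,h$. Hence
$$
g_s(x+\tau e^{-s}z)\,g_s(x)^{-1}\to\exp(\tau E)
$$
uniformly on $B$. Translating $B$ by $\tau e^{-s}z$ changes it by a set of measure $o(1)$. ∎

### 3.2. Linearisation

There are countably many $\mathbb Q$-subgroups, so at least one of them, $\mathbf H$, satisfies
$$
\nu\{g\Gamma:\mathbf H_g=\mathbf H\}>0. \tag{3.2}
$$
For any such $\mathbf H$, let $\mathfrak h$ be its real Lie algebra, and let $\xi\in\bigwedge^{\dim\mathfrak h}\mathfrak{sl}_{n+1}(\mathbb Z)$ be a primitive multivector representing $\mathfrak h$. Let $\mathbf G$ be the stabiliser of $\xi$ in $SL_{n+1}$, with real Lie algebra $\mathfrak g$. Since $\mathbf H$ has no characters, it is a normal subgroup of $\mathbf G$. We allow $\mathbf H=SL_{n+1}$.

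**Proposition 3.2.** *After replacing $\mathbf H$ by a $\Gamma$-conjugate, there is a set $D\subset B$ of positive measure with the following property. For each $x\in D$, along a subsequence depending on $x$,*
$$
g_{s_i}(x)=k_i\gamma_i,\qquad\gamma_i\in\Gamma\cap\mathbf G,\qquad k_i\to k,
$$
*where $\mathbf H_k=\mathbf H$ and $k\Gamma\in\operatorname{supp}\nu$.*

*Proof.* Choose a compact set $K\subset\{g:\mathbf H_g=\mathbf H,\ g\Gamma\in\operatorname{supp}\nu\}$ with $\nu(K\Gamma)=2\sigma>0$. Let $k\in K$ and $\xi'=\gamma\xi\in\Gamma\xi$. The equation $E\wedge k\xi'=0$ means that $k^{-1}Ek\in\gamma\mathfrak h\gamma^{-1}$. By the minimality of $\mathbf H_k$, this happens exactly when $\xi'=\pm\xi$.

Let $\kappa\in(0,1)$ be small, put $M=1+\max_K\|k\xi\|$, and consider the norm
$$
\psi(v)=\max\{\kappa\|v\|/M,\ A\|E\wedge v\|\},
$$
where $\|\cdot\|$ is the supremum norm. Since $\Gamma\xi$ is discrete, we can choose $A$ so large that $\psi(k\xi')>2$ for all $k\in K$ and $\xi'\in\Gamma\xi\setminus\{\pm\xi\}$. Then, for all $k$ in some neighbourhood of $K$,
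$$
\psi(k\xi)<\kappa,\qquad\psi(k\xi')>1\quad(\xi'\in\Gamma\xi\setminus\{\pm\xi\}). \tag{3.3}
$$

Inside this neighbourhood, take bounded open sets $K_i$ shrinking to $K$. After passing to a subsequence, $\nu_{s_i}(K_i\Gamma)\ge\sigma$. Let $D_i(\xi')$ be the set of $x\in B$ such that $g_{s_i}(x)\in K_i\gamma$ for some $\gamma\in\Gamma$ with $\gamma\xi'=\xi$. The union $D_i$ of these sets has measure at least $\sigma\mu_d(B)$.

By Lemma 2.3 and (2.3), there is a finite set $\mathcal F\subset\Gamma\xi$ such that $\sup_B\psi(g_s(x)\xi')>1$ for all $\xi'\notin\mathcal F$ and all $s\ge0$.

Suppose $x\in D_i(\xi')$ with $\xi'\notin\mathcal F$. By continuity, there is a closed ball $B_x\subset3B$ centred at $x$ on which the maximum of $\psi(g_{s_i}(\cdot)\xi')$ is exactly $1$. By (3.3), at a point of $D_i$ this function is either less than $\kappa$ or greater than $1$. So it is less than $\kappa$ on $D_i\cap B_x$, and goodness gives
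$$
\mu_d(D_i\cap B_x)\ll\kappa^\alpha\mu_d(B_x).
$$
By the Besicovitch covering theorem, all such $x$ form a set of measure $O(\kappa^\alpha)\mu_d(B)$. The implied constant is independent of $\kappa$, $A$ and $i$. We choose $\kappa$ so that this measure is less than $\sigma\mu_d(B)/2$.

It follows that, for some $\xi'=\gamma_0^{-1}\xi\in\mathcal F$, the measure of $D_i(\xi')$ does not tend to zero. Replacing $\mathbf H,K,K_i$ by $\gamma_0^{-1}\mathbf H\gamma_0,K\gamma_0,K_i\gamma_0$, we may assume that $\xi'=\xi$. Take $D=\limsup_iD_i(\xi)$. ∎

If $I$ is a rational $\mathbf G$-stable subspace of a tensor space, then $\gamma_i$ fixes a multivector representing $I$ up to sign. Consequently,
$$
\omega_x(I)=0\quad\text{and}\quad kI=\rho(x)\operatorname{gr}_xI\qquad(x\in D). \tag{3.4}
$$

**Lemma 3.3.** *For $x\in D$, the matrix $k^{-1}Z_0k$ lies in $\mathfrak g$. The line $\ell(x)$ is the $(-\theta)$-eigenspace of a $\mathbf G(\mathbb R)$-conjugate of this matrix.*

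*Proof.* We have $a_{s_i}\rho(x)u(x)\xi=k_i\xi\to k\xi$. So $k_i\xi$ has no component of positive weight, and $k\xi$ has weight zero. This proves the first claim.

Let $\Pi\subset SL(V)$ be the stabiliser of the flag $V_0\subset V_0\oplus V_1$. Its Lie algebra is the sum of the nonpositive weight spaces of $\mathfrak{sl}(V)$. Choose a graded complement $\mathfrak m$ to $\operatorname{Lie}\Pi+k\mathfrak gk^{-1}$. All weights of $\mathfrak m$ are positive. For large $i$, the implicit function theorem gives
$$
k_i\in\Pi\exp(Y)\,k\,\mathbf G(\mathbb R)\qquad\text{with }Y\in\mathfrak m .
$$
Then $\exp(Y)k\xi$ has no component of positive weight.

Suppose $Y\neq0$, and let $Y_j$ be its nonzero component of least weight $j$. The weight $j$ component of $\exp(Y)k\xi$ is $Y_j\cdot k\xi$. This is nonzero, because $Y_j\notin k\mathfrak gk^{-1}$, and we have a contradiction.

So $Y=0$ and $g_{s_i}(x)\in\Pi k\mathbf G(\mathbb R)$. Since $\ell(x)=g_{s_i}(x)^{-1}V_0$, the second claim follows. ∎

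### 3.3. An irreducible rational quotient

Let $\mathfrak r$ be the Lie algebra of the unipotent radical of $\mathbf G$. Put $W=\mathfrak rV$, and let $\pi:V\to V/W$ be the quotient map. The subspace $W$ is proper, rational and $\mathbf G$-stable.

We claim that $\mathfrak g$ acts absolutely irreducibly on $V/W$. Write $(V/W)\otimes\mathbb C$ as a direct sum of irreducible modules. By Lemma 3.3, for $x\in D$ the space $\pi\ell(x)$ is a full eigenspace of an element of $\mathfrak g$. It has dimension at most one, so it lies in one of the summands. Some summand therefore contains $\pi\ell(x)$ for a set of $x$ of positive measure. By nondegeneracy, this summand is the whole space.

It follows that the traceless part $\mathfrak s$ of the image of $\mathfrak g$ in $\mathfrak{gl}(V/W)$ is semisimple, defined over $\mathbb Q$, and absolutely irreducible.

Remove from $D$ the null set where one of our almost everywhere statements about $W$ fails. By (3.4) and (2.1), $W$ is critical, so $d_W,m_W\ge1$. By (3.4) again, $Z=k^{-1}Z_0k$ acts on $V/W$ with eigenvalues $-\theta,1-\theta,2-\theta$, of multiplicities $1,d_W,m_W$. Its trace there is $-\delta(W)=0$. Hence Lemma 2.4 applies.

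The matrix $k^{-1}Ek$ lies in $\mathfrak h$, and its image lies in $\mathfrak s_1$. By (3.1) and (3.4), $E^2e_0\notin kW$, so this image has nonzero square. Since $\mathfrak h$ is an ideal of $\mathfrak g$, Lemma 2.4(2) shows that
$$
\text{the image of }\mathfrak h\text{ in }\mathfrak{gl}(V/W)\text{ contains }\mathfrak s. \tag{3.5}
$$

Suppose that the invariants of $\mathfrak s$ are generated by a form $P$ of degree $r$. Since $\mathfrak s$ is rational, we can take $P$ rational. By Lemmas 2.4(3) and 3.3, $\pi\ell(x)\subset X_P$ for $x\in D$, and hence for all $x$ by analyticity. Moreover,
$$
\eta_*=\frac{d_W+2}{2m_W+d_W}=\frac1{r-1}.
$$
As $F(U)$ is not exceptional, $P$ has a nontrivial rational zero.

So, in both cases of Lemma 2.4(3), there is a rational $\bar v\neq0$ in $V/W$ at which all homogeneous invariants of positive degree vanish. Let $S$ be the connected real group with Lie algebra $\mathfrak s$. The Hilbert–Mumford criterion over $\mathbb R$ [Bi] states that such a vector is contracted to zero by a one-parameter subgroup of $S$.

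### 3.4. Completion of the proof

Fix $x\in D$ and its element $k$. Put $H=\mathbf H(\mathbb R)^\circ$. By Lemma 3.1 and Theorem R,
$$
kH\Gamma\subset\operatorname{supp}\nu. \tag{3.6}
$$

**Step 1: lifting the quotient.** Choose a rational Levi subalgebra $\mathfrak l\subset\mathfrak h$. By (3.5), it maps onto $\mathfrak s$. A diagonalisable derivation preserves some Levi subalgebra [Mo], and all Levi subalgebras are conjugate under $H$. So, after replacing $k$ by $kh$ for some $h\in H$, we may assume that $Z=k^{-1}Z_0k$ normalises $\mathfrak l$. This changes neither (3.6) nor the eigenvalues of $Z$ on $V/W$.

Write $Z=Z_1+Z_2$, where $Z_1\in\mathfrak l$ and $Z_2$ commutes with $\mathfrak l$. On $V/W$ the matrix $Z_2$ is scalar and traceless, so it vanishes there.

Let $V'$ be a rational $\mathfrak l$-stable complement to $W$. The isotypic component of $V'$ in $V$ has the form $V'\otimes A$, with $Z_1$ acting on the first factor and $Z_2$ on the second. On $V'$, the matrix $Z_1$ has both $-\theta$ and $2-\theta$ as eigenvalues. These are the extreme eigenvalues of $Z$ on $V$, so every eigenvalue of $Z_2$ on $A$ is zero. Since $-\theta$ is a simple eigenvalue of $Z$, we get $\dim A=1$.

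Thus $V'$ is $Z$-stable and $Z=Z_1$ on it. In particular, $V'$ is a sum of eigenspaces $V'_0\oplus V'_1\oplus V'_2$ with $V'_0=\mathbb Rk^{-1}e_0$. We identify $V'$ with $V/W$. Every element of $S$ is then the restriction of an element of $H$.

**Step 2: reaching the target.** Let $v\in V'$ be a primitive integer vector proportional to $\bar v$. There are $v_j\in Sv$ with $v_j\to0$, and we may assume that $v_j/\|v_j\|$ converges. By irreducibility, after applying a fixed element of $S$, the $V'_0$-component of $v_j$ has norm $\gg\|v_j\|$.

By Lemma 2.4(1), bounded elements of $\exp\mathfrak s_1$ remove the $V'_1$-components without changing the $V'_0$-components. The resulting vectors still tend to zero. Now apply $\exp(-\tau_jZ_1)$, with $\tau_j\to+\infty$ chosen so that the $V'_0$-component becomes $\pm Rk^{-1}e_0$. The $V'_2$-component is multiplied by $e^{-(2-\theta)\tau_j}$, so it still tends to zero.

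We have found $h_j\in H$ with $\pm kh_jv\to Re_0$. By (3.6), for every open $\Omega_1\ni Re_0$, the open set of lattices with a primitive vector in $\Omega_1$ meets $\operatorname{supp}\nu$. So it has positive $\nu$-measure, and its $\nu_{s_i}$-measure is bounded below for large $i$.

This holds for every limit $\nu$. Choosing $B$ and $\Omega_1$ at the outset so that $\rho(x)^{-1}\Omega_1\subset\Omega$ on $B$, we obtain Theorem 1.3. ∎

## 4. Counting rational points

### 4.1. Adapted coordinates

By Lemma 2.1, there is a smallest rational critical subspace $W$. It may be $0$ or $V$.

Suppose $W\ne V$. Take a point of $\widehat{\mathcal M}\setminus W$ at which the projection to $V/W$ has maximal rank. Take a basis of the integer linear forms which contains a basis of those vanishing on $W$. Among the latter, choose $q$ nonzero at the point, changing its sign to make it positive. Choose $d_W$ more of them, $\mathbf a'$, which together with $q$ are independent on the tangent space. Complete these by further basis forms $\mathbf a''$ to coordinates on the tangent space.

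After this unimodular change of variables, a piece of $\widehat{\mathcal M}$ is the cone over $F(U)$, where
$$
x=(x',x''),\qquad f(x)=(f'(x'),f''(x)),\qquad W=\{q=0,\ \mathbf a'=0,\ \mathbf b'=0\}.
$$
Here primes label blocks of coordinates, and $f'$ is independent of $x''$ by the rank condition.

The graph $\mathcal M'$ of $f'$ is nondegenerate, and its projections are projections of $\mathcal M$. Since $W$ is critical, $\mathcal M'$ is semistable with the same $\eta_*$. If $\mathcal M'$ is exceptional, then so is $\mathcal M$. Both $a_s$ and $u(x)$ preserve $W$, and $\Lambda_s(x)$ projects onto the lattice $\Lambda'_s(x')$ attached to $\mathcal M'$.

If $W=V$, we use any graph chart. In either case, let $B$ be a small ball about a point $x_0\in U$.

**Lemma 4.1.** *There is $C_1$ such that, for each $s\ge0$, we have $\lambda_{n+1}(\Lambda_s(x))\le C_1$ on at least half of $B$. If $W\ne0$, the last minimum of $\Lambda_s(x)\cap W$ tends to $0$ in measure.*

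*Proof.* Let $W_1$ be $V$ or $W$, and let $g$ be the restriction of $a_su(x)$ to $W_1$. Since $W_1$ is critical, $\det g=\det a_s$.

A nonzero decomposable $y\in\bigwedge^jW_1^*$ with $j\ge1$ has an annihilator $W_2\subsetneq W_1$. For a suitable multivector $w$ representing $W_2$, the inverse transpose $g^*$ satisfies $\|g^*y\|=\|gw\|/\det g$. By (2.1), its growth rate is $\delta(W_2)\ge0$ for almost every $x$. If $W_1=W$ and $y$ is rational, the rate is positive, by the minimality of $W$.

Apply Lemma 2.5 to $g^*$. Then use Mahler's relation $\lambda_l(\Lambda)\lambda_1(\Lambda^*)\asymp1$ for lattices of rank $l$. ∎

### 4.2. Proof of Theorem 1.1

Choose $\chi>0$ such that the first coordinate of $\chi\tilde F(x_0)$, in the original variables, is $e^{-1/2}$. Given $\epsilon$ and $t$, define
$$
Q=\chi e^t,\qquad e^{-2s}=\epsilon/Q,\qquad R=Qe^{-\theta s}=(\epsilon Q^{\eta_*})^{\theta/2}.
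$$
Then $s\to\infty$ as $t\to\infty$, uniformly in $\epsilon<1$, and
$$
e^{ds}R^{n+1}/\det a_s=\epsilon^mQ^{d+1}. \tag{4.1}
$$

Let $\Omega=\{w:\|w-e_0\|<\beta\}$ with $\beta$ small. Let $\mathcal N(x)$ be the number of primitive vectors of $\Lambda_s(x)$ in $R\Omega$. If $v=(q,\mathbf a,\mathbf b)$ and $a_su(x)v\in R\Omega$, then
$$
|q-Q|<\beta Q,\qquad\|\mathbf a-qx\|<\beta Qe^{-s},\qquad\|\mathbf b-qf(x)-Df(x)(\mathbf a-qx)\|<\beta\epsilon.
$$
Taylor's formula gives
$$
\|\mathbf b-qf(\mathbf a/q)\|\le(\beta+O(\beta^2))\epsilon. \tag{4.2}
$$
Also $v/Q$ is close to $\tilde F(x_0)$, since $\beta$ and $B$ are small. So the original denominator of $v$ lies in $(e^{t-1},e^t)$. If $v$ is primitive, it is therefore counted by $N(C_2\epsilon,t)$, for a fixed constant $C_2$.

A given $v$ arises from a set of $x$ of measure at most $e^{-ds}$. Hence $N(C_2\epsilon,t)\ge e^{ds}\int_B\mathcal N$. By (4.1), it suffices to prove
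$$
\int_B\mathcal N(x)\,dx\gg R^{n+1}/\det a_s. \tag{4.3}
$$

*Part 1.* For $R$ above a suitable constant $R_0$, apply Lemma 2.2 to $R^{-1}\Lambda_s(x)$ for those $x$ given by Lemma 4.1. This proves (4.3).

*Part 2.* It remains to treat $R\in[R_1,R_0]$ for an arbitrary $R_1>0$. If $W=V$, then $\lambda_{n+1}(\Lambda_s(x))\to0$ in measure, and Lemma 2.2 applies again.

Otherwise, by compactness, each $R\Omega$ contains one of finitely many products $\Omega'\times\Omega''$. Here $\Omega'$ is a neighbourhood of a positive multiple of $e_0$ in $V/W$, and $\Omega''$ is a neighbourhood of $0$ in $W$. By Theorem 1.3 for $\mathcal M'$, the lattice $\Lambda'_s(x')$ has a primitive vector $w'\in\Omega'$ for all $x$ in a subset of $B$ whose measure is bounded below. This proves (4.3) if $W=0$.

If $W\ne0$, the lifts of $w'$ to $\Lambda_s(x)$ are all primitive. They form a coset of $\Lambda_s(x)\cap W$, which has covolume $\det a_s$. By Lemmas 4.1 and 2.2, outside a set of $x$ of measure $o(1)$, there are $\gg1/\det a_s$ lifts in $\Omega'\times\Omega''$. This proves (4.3).

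*Part 3.* A point $v$ counted by $N(\epsilon,t)$ has norm $O(e^t)$ and lies within $O(\epsilon)$ of $\widehat{\mathcal M}$. The form $P\circ\pi$ vanishes to order $r-1$ on this cone. Therefore
$$
|P(\pi v)|\ll e^t\epsilon^{r-1}\le c^{r-1}. \tag{4.4}
$$
The numbers $P(\pi v)$ have bounded denominators. So they vanish when $c$ is small, and anisotropy gives $\pi v=0$. ∎

### 4.3. Proof of Corollary 1.2

The variety $\mathbb P(X_P)$ is smooth and irreducible, and it lies in no hyperplane. Hence $\mathcal M$ is Zariski dense in it, and is nondegenerate. By Zariski density, the numbers $d_W$ are invariant under the real group preserving $P$, which acts irreducibly on $V$. The smallest critical subspace is proper and invariant, so it is $0$. Thus $\mathcal M$ is semistable, and Theorem 1.1 gives everything except the upper bound.

Cover the closure of $\mathcal M$ by finitely many charts, and take $Q=e^t$. For $w\in\Omega$, the vector $(a_su(x))^{-1}w$ has norm $O(e^{\theta s})$. By (4.2), it lies within $O(e^{(\theta-2)s})$ of $X_P$. Since $r\theta=2(r-1)$, the estimate used in (4.4) shows that $P\circ(a_su(x))^{-1}$ is uniformly bounded on $\Omega$. So its coefficients are bounded, and for every nonzero integer vector $v$,
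$$
1\ll|P(v)|\ll\|a_su(x)v\|^r.
$$
Thus $\lambda_1(\Lambda_s(x))\gg1$, and $\Lambda_s(x)$ has $O(R^{n+1})$ nonzero vectors of norm $O(R)$. Every point counted by $N(\epsilon,t)$ gives such a vector for some $x$ in a fixed $e^{-s}$-net. By (4.1), $N(\epsilon,t)\ll\epsilon^me^{t(d+1)}$. ∎

## 5. Further results

Throughout this section $\mathcal M=F(U)$ is semistable, so $\eta_*=(d+2)/(2m+d)$.

### 5.1. The predicted constant

For a closed ball $B\subset U$, let $N(B;\epsilon,t)$ count the primitive $(q,\mathbf a,\mathbf b)$ with
$$
e^{t-1}\le q<e^t,\qquad\mathbf a/q\in B,\qquad\|qf(\mathbf a/q)-\mathbf b\|\le\epsilon,
$$
in the supremum norm. The real solutions of these inequalities have volume
$$
\mathcal V=\frac{2^m(1-e^{-d-1})}{d+1}\,\mu_d(B)\,\epsilon^me^{t(d+1)}.
$$

**Theorem 5.1.** *Suppose that no nonzero rational form of any degree $r\ge1$ vanishes to order at least $r/(1+\eta_*)$ along $\widehat{\mathcal M}$. Then for every $c>0$, uniformly in $ce^{-\eta_*t}\le\epsilon<1$,*
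$$
N(B;\epsilon,t)\ge(1-o(1))\,\mathcal V/\zeta(n+1)\qquad(t\to\infty).
$$

For a hypersurface, the hypothesis says that $\mathcal M$ lies in no rational quadric. So this extends the analytic case of Smith's counting theorem [Sm] to higher codimension.

*Proof.* We use §§3.1–3.2, with one more condition on $z$. For a rational space $I$ of forms of degree $r$, consider the equation $\Phi_x\operatorname{gr}_xI=0$. On the open set where $\omega_x(I)$ is maximal, it is given by analytic equations on $U\times\mathbb R^d$. So it holds there either for all $(x,z)$ or on a null set. We choose $z$ so that, for every $I$ of the second kind, it holds only for a null set of $x$.

**Step 1: a group $\mathbf H$ satisfying (3.2) has no nonconstant invariant polynomial.** Suppose that the space $I$ of invariant forms of some degree $r\ge1$ is nonzero. It is rational and $\mathbf G$-stable. For $x\in D$, the matrix $E$ annihilates $kI$. By (3.4) and the choice of $z$, the equation $\Phi_x\operatorname{gr}_xI=0$ therefore holds for every direction $z$, on any ball where $\omega_x(I)$ is maximal.

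On such a ball the spaces $I_j(x)=\{P\in I:\omega_x(P)\le j\}$ have constant dimension. Let $P(x)$ be an analytic section of $I_j(x)$. In the identity
$$
\partial_z(uP)=\Phi_xuP+u\,\partial_zP,
$$
the left side has weights at most $j$. So does $\Phi_xuP$, because $\Phi_x$ kills the weight $j$ component of $uP$. Hence $\partial_zP\in I_j(x)$, and $I_j(x)$ is constant.

By Lemma 2.3, all weights of $\operatorname{gr}_xI$ are then nonnegative. By (3.4) their sum is zero, so they all vanish. Thus $P\circ(a_su(x))^{-1}$ stays bounded for each $P\in I$. Evaluating it at $(1,0,w_2)$ gives
$$
|P(\tilde F(x)+(0,0,h))|\ll\|h\|^{r\theta/2}\qquad(h\to0).
$$
Since $r\theta/2=r/(1+\eta_*)$, this contradicts the hypothesis.

**Step 2: the mean number of primitive vectors.** The group $\mathbf H$ is connected and has no characters. So an invariant hypersurface, or a nonconstant invariant rational function, would give a nonconstant invariant polynomial. By Rosenlicht's theorem, $\mathbf H$ therefore has an open orbit whose complement has codimension at least two. The real points of this orbit form a connected open cone of full measure, which is a single $H$-orbit.

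We now use an argument from [Sm]. Average the counting measure of primitive vectors over the homogeneous space $gH\Gamma$. On the open orbit of $gHg^{-1}$ the result is invariant, so it is a multiple, possibly infinite, of Lebesgue measure. Dilating a ball and using Fatou's lemma shows that the multiple is at least $1/\zeta(n+1)$. By Theorem R, $\nu$ is an average of such homogeneous measures. Hence, for open $A\subset V$,
$$
\int_X\#(\Lambda_{\rm prim}\cap A)\,d\nu(\Lambda)\ge\operatorname{vol}(A)/\zeta(n+1). \tag{5.1}
$$

**Step 3: counting.** Repeat §4.2 with $Q=e^t$ and
$$
\Omega=\{w:\ e^{-1}<w_0<1,\ \|w_1\|<\beta w_0,\ \|w_2\|<1-\beta\}.
$$
For small $\beta$, large $t$, and any fixed compact $B_1$ in the interior of $B$, this gives
$$
N(B;\epsilon,t)\ge(2\beta)^{-d}e^{ds}\int_{B_1}\mathcal N(x)\,dx .
$$
In view of (4.1), on letting $\beta\to0$ it suffices to show that the integral is at least $(1-\kappa)\mu_d(B)\operatorname{vol}(R\Omega)/\zeta(n+1)$, for any given $\kappa>0$ and a suitable $B_1$. We may work along a sequence on which $R$ converges in $(0,\infty]$.

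If $R\to\infty$, use Lemma 2.5 and the usual asymptotic formula for primitive vectors, which is uniform on compact subsets of $X$.

If $R\to R_\infty<\infty$, take an open $\Omega_1$ of nearly the same volume as $\Omega$, with $\overline{\Omega_1}\subset\Omega$. By Vitali's theorem, most of $B$ is covered by a finite disjoint union $B_1$ of balls as in §3.1, on each of which $\rho(x)^{-1}\overline{\Omega_1}\subset\Omega$. On each ball, pass to a limit measure and apply (5.1) with $A=R_\infty\Omega_1$. The integrand in (5.1) is lower semicontinuous, so the required bound follows. ∎

### 5.2. A Jarník–Besicovitch theorem

Let $\mathcal S(\tau)$ be the set of $y\in\mathbb R^n$ such that $\|y-\mathbf p/q\|<q^{-1-\tau}$ for infinitely many $(q,\mathbf p)$.

**Theorem 5.2.** *For $1/n\le\tau<(d+2)/(2m+d)$,*
$$
\dim_H(\mathcal M\cap\mathcal S(\tau))\ge\frac{n+1}{1+\tau}-m .
$$
*For the manifolds of Corollary 1.2, equality holds throughout this range, and $\mathcal M\cap\mathcal S(\tau)$ is empty when $\tau>(d+2)/(2m+d)$.*

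*Proof.* Fix $\tau'\in(\tau,\eta_*)$. Put $\sigma=(d+1-m\tau')/d$ and
$$
b_t=\operatorname{diag}(e^{-t},e^{(\sigma-1)t}I_d,e^{\tau't}I_m)\in SL(V).
$$
The triple $(-1,\sigma-1,\tau')$ is a convex combination of the nondecreasing triples $(-1,1/n,1/n)$ and $\theta^{-1}(-\theta,1-\theta,2-\theta)$. In particular, $2\sigma-1\ge\tau'$.

The generic growth rate of a proper subspace under $b_tu(x)$ is linear in a nondecreasing triple. It is nonnegative at the first triple by nondegeneracy, and at the second by semistability. So Lemma 2.5 applies. For each $t$, the lattices $b_tu(x)\mathbb Z^{n+1}$ therefore have uniformly bounded covering radius outside a set of $x\in B$ of arbitrarily small measure.

For the remaining $x$, a lattice vector near a large fixed multiple of $e_0$ gives integers with
$$
q\asymp e^t,\qquad\|x-\mathbf a/q\|\ll q^{-\sigma},\qquad\|qf(\mathbf a/q)-\mathbf b\|\ll q^{-\tau'}+q^{1-2\sigma}\ll q^{-\tau'}.
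$$
Fix a small $\kappa\in(0,\tau'-\tau)$, and consider all integer triples with $\|qf(\mathbf a/q)-\mathbf b\|<q^{-\tau'+\kappa}$. We have shown that almost every $x\in B$ lies in infinitely many of the balls $B(\mathbf a/q,q^{-\sigma+\kappa})$.

The mass transference principle [BV] states that, in this situation, raising the radii to a power $A\ge1$ leaves a limsup set of dimension at least $d/A$. So the limsup set of the balls $B(\mathbf a/q,q^{-1-\tau'})$ has dimension at least $d(\sigma-\kappa)/(1+\tau')$. Its image under $F$ lies in $\mathcal S(\tau)$. Letting $\tau'\to\tau$ gives the lower bound.

The manifolds of Corollary 1.2 contain no rational points, so approximations to their points may be taken in lowest terms. For $\tau<\eta_*$, those with $q\asymp e^t$ give $O(e^{(d+1-m\tau)t})$ balls of radius $O(e^{-(1+\tau)t})$. The Hausdorff–Cantelli lemma gives the matching upper bound. For $\tau>\eta_*$ there are no such approximations once $t$ is large. ∎
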